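\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem,booktabs}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\LP}{LP}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\rk}{rk}
\setlist{itemsep=2pt,topsep=4pt}
\numberwithin{equation}{section}
\title{A Short Proof of Improved Bounds for\\Asymmetric TSP and Path TSP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof that asymmetric TSP and asymmetric path TSP can be
approximated in polynomial time within factors $11$ and $35/3$ of their
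subtour relaxations. This implies the recent common guarantee
$R_*+\varepsilon$, where $R_*\approx12.2604$, and the bound $R_*$ on both
integrality ratios [Hajiaghayi, Yun, 2026]. We keep the laminar framework
[Svensson, Tarnawski, V\'egh, 2020; Traub, Vygen, 2025] but remove its two
most involved parts, Svensson's algorithm and the subtour-cover subroutine.
In their place we repeatedly delete a longest shortest path from a strongly
connected component, and then connect all deleted paths with one
minimum-cost circulation. The same argument gives factor $4$ for
node-weighted digraphs.
\end{abstract}

\section{Introduction}
In the asymmetric traveling salesman problem (ATSP), we are given a digraph
with nonnegative arc costs and seek a cheapest \emph{tour}, that is, a closed
walk through all vertices. Asymmetric path TSP prescribes two distinct
vertices $s,t$ and seeks a cheapest spanning $s$--$t$ walk. We write $\LP$
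and $\LP_{s,t}$ for the values of the two subtour relaxations, which are
recalled in Section~\ref{sec:prelim}.

Svensson, Tarnawski, and V\'egh~\cite{STV20} showed that ATSP has a
constant-factor approximation. After improvements by Traub and
Vygen~\cite{TV22,TV25} and Vygen~\cite{Vyg26}, Hajiaghayi and
Yun~\cite[Theorem~1.1]{HY26} reached the LP-relative factor
$R_*+\varepsilon$ for both problems, where
\[
 R_*=6+\sqrt2+\sqrt{15+6\sqrt2}\approx12.2604 .
\]
We prove their theorem by a much shorter argument, which also gives smaller
constants.

\begin{theorem}[Approximation guarantees]\label{thm:main}
Let the arc costs be nonnegative and rational. In a strongly connected
digraph, a tour of cost at most $11\LP$ can be computed in polynomial time.
Whenever the path relaxation is feasible, a spanning $s$--$t$ walk of cost at
most $\frac{35}{3}\LP_{s,t}$ can be computed in polynomial time. In
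particular, both integrality ratios are at most $35/3<R_*$.
\end{theorem}

The works above reduce ATSP to \emph{vertebrate pairs}. In such a pair the
costs come from a laminar dual solution $y$, and a given closed walk $B$, the
backbone, meets all nonsingleton sets of the laminar family. A
$(\kappa,\eta)$-algorithm extends $B$ to a tour at added cost at most
$\kappa\LP+\eta\sum_{v\notin B}2y_{\{v\}}$. With $\kappa=2$, Vygen obtains any
$\eta>4+2\sqrt2$, and Hajiaghayi and Yun obtain any $\eta>3+2\sqrt2$. Both
use Svensson's algorithm~\cite{Sve15}, which computes a sequence of subtour
covers and restarts whenever it can improve a potential. Our simplification
lies in this step.

\begin{theorem}[Vertebrate pairs]\label{thm:vertebrate}
Vertebrate pairs admit a polynomial-time $(2,3)$-algorithm.
\end{theorem}

The algorithm rounds a single circulation. It needs no restarts, vertex
budgets, or degree bounds. Because $\eta$ is small, we also do without the
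transportation prices and passage-dependent charging of~\cite{HY26}. Our
proof of Theorem~\ref{thm:main} assumes only basic network flow theory and the
standard laminar form of an optimal dual solution
(Proposition~\ref{prop:dual}). Everything else is proved here.

\paragraph{Relation to previous work.}
Table~\ref{tab:history} lists the recent bounds. The new part of this paper
is Section~\ref{sec:cores}, and its two steps have precedents.
Svensson~\cite{Sve15} forces an integral circulation to cross each part of a
partition by rerouting one unit of flow through an auxiliary vertex. We use
detours that leave the interior flow in place, and can therefore treat nested
sets simultaneously. A longest path is used to pay for crossings of a dual
set in~\cite{STV20,TV22}. We apply this idea to strongly connected
components, in a deletion recursion like the one that defines cycle
rank~\cite{Egg63}.

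The remaining arguments are known, and we include short proofs of the cases
we need. Backbones, witness flows, and the split graph, with its loss of a
factor two, come from~\cite{STV20,TV22}. Nice paths and the recursion of
Section~\ref{sec:recursion} are due to Traub and
Vygen~\cite[Lemmas~7.5, 7.6, and~7.13]{TV25}. In
Section~\ref{sec:guarantees}, the two cheap $s$--$t$ paths are due to
K\"ohne, Traub, and Vygen~\cite{KTV20}. The comparison of two initial walks
is due to Hajiaghayi and Yun, and $35/3$ is the value of their transfer
formula~\cite[Theorem~1.2]{HY26} at $(\kappa,\eta)=(2,3)$.

Li~\cite{Li26} recently reduced the path problem to the tour problem with an
arbitrarily small loss. With Theorem~\ref{thm:main}, this gives a path factor
of $11+\varepsilon$, measured against the integral optimum rather than the
relaxation.

\begin{table}[tb]
\centering\small
\begin{tabular}{@{}lrr@{}}
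\toprule
Work & ATSP & Asymmetric path TSP\\
\midrule
Traub and Vygen~\cite{TV25} & $17+\varepsilon$ & $17+\varepsilon$\\
Vygen~\cite{Vyg26} & $<14.7$ & $15$\\
Hajiaghayi and Yun~\cite{HY26} & $R_*+\varepsilon$ & $R_*+\varepsilon$\\
\textbf{This paper} & $11$ & $35/3$\\
\bottomrule
\end{tabular}
\caption{Recent guarantees relative to the subtour relaxations.}
\label{tab:history}
\end{table}

\paragraph{Organization.}
Section~\ref{sec:overview} explains the idea, and Section~\ref{sec:prelim}
collects the standard tools. Section~\ref{sec:cores} proves
Theorem~\ref{thm:vertebrate}. Sections~\ref{sec:recursion}
and~\ref{sec:guarantees} deduce Theorem~\ref{thm:main}.

\section{Technical overview}\label{sec:overview}

\subsection{Connectivity from one circulation}
Suppose first that the cost of an arc is the weight $w(v)$ of its head. Delete
a longest shortest path, split what remains into strongly connected
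components, and repeat in each of them. The components that arise form a
laminar family. We call the path deleted from a component its \emph{core}.

The cores partition the vertices, so the diameters of all these components
sum to at most $w(V)$. Moreover, a closed walk can leave a component and come
back only by way of the core of a larger component. To connect the graph, it
therefore suffices to find, for each component other than $V$, a closed walk
that contains its core and leaves the component.

The LP solution sends at least one unit of flow into each such component. We
make one unit travel from its point of entry to the core, along the core, and
back to the same point. This costs at most three diameters and takes no flow
away from smaller components. Each core then becomes an arc with lower
bound one, and integrality of circulations supplies all the required closed
walks at once. The resulting tour costs at most $\LP+3w(V)$.

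\subsection{From node weights to tours and paths}
For general costs, LP duality lets us charge an arc for the laminar sets it
enters. Given a backbone, we contract the maximal sets it misses and treat
them as weighted vertices. A two-layer copy of the graph ensures that a closed
walk crossing any other laminar set meets the backbone. Away from the backbone
the costs are thus node weights, and the argument above applies after the flow
is doubled. The contracted sets are completed recursively. For the path
problem the backbone is an $s$--$t$ walk, and we take the better of two
choices.

\section{Preliminaries}\label{sec:prelim}
Digraphs may have parallel arcs but no loops, and all numerical data are
rational. Paths are simple and may consist of one vertex. We identify a walk
with its vertex set or its arc multiset when the meaning is clear. An arc
multiset is \emph{Eulerian} if it enters and leaves each vertex equally often;
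it need not be connected. The arcs entering and leaving a set $S$ are
$\delta^-(S)$ and $\delta^+(S)$, and $x(S\to S')$ is the value of $x$ on the
arcs from $S$ to $S'$. We put $c(x)=\sum_ec(e)x_e$ and
$\diver x(v)=x(\delta^+(v))-x(\delta^-(v))$.

A circulation $x\ge0$ is \emph{feasible} if $x(\delta^-(S))\ge1$ for every
nonempty proper vertex set $S$. A set with $x(\delta^-(S))=1$ is
\emph{tight}. For a digraph $G=(V,E)$, the value $\LP$ is the least cost of a
feasible circulation, and
\[
 \LP_{s,t}=\min\bigl\{c(x): x\ge0,\ \diver x=\mathbf 1_s-\mathbf 1_t,\
 x(\delta^+(S))\ge1\text{ for }\emptyset\ne S\subseteq V\setminus\{t\}\bigr\}.
\]

\subsection{Laminar instances and coverage}
We use the following form of complementary slackness; see
\cite[Section~3]{TV22} and \cite[Theorem~7.4]{TV25} for tours, and
\cite[Lemmas~9.9 and~9.10]{TV25} for paths.

\begin{proposition}[Laminar duality]\label{prop:dual}
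For either relaxation, one can compute in polynomial time an optimal solution
$x$, a laminar family $\mathcal L$ of tight sets, masses $\mu_L\ge0$ for
$L\in\mathcal L$, and vertex potentials $\pi$ with the following properties.
After the arcs with $x_e=0$ are deleted, each $G[L]$ is strongly connected
and each arc satisfies
\begin{equation}\label{eq:dual}
 c(uv)=\ell(uv)+\pi_v-\pi_u,\qquad\text{where}\quad
 \ell(e)=\sum_{L\in\mathcal L:\,e\in\delta^-(L)}\mu_L .
\end{equation}
In the path case, no member of $\mathcal L$ contains $s$ or $t$.
\end{proposition}

The cited sources charge $y_L=\mu_L/2$ both for entering and for leaving $L$.
The two conventions differ only by the potential $v\mapsto\sum_{L\ni v}y_L$.

A \emph{laminar instance} is a digraph $G=(V,E)$ with a feasible circulation
$x$, a laminar family $\mathcal L$ containing $V$, and masses $\mu\ge0$, such
that every member of $\mathcal L$ induces a strongly connected subgraph and
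every member except $V$ is tight. We call the members \emph{regions}, and we
call $\ell$ from~\eqref{eq:dual} the \emph{length}.

\begin{lemma}[Nice paths]\label{lem:nice}
For any vertices $u,v$ of a laminar instance, one can find in polynomial time
a $u$--$v$ path $P_{uv}$ whose vertices in each region are consecutive.
\end{lemma}
\begin{proof}
Start with any $u$--$v$ path and scan the regions by nonincreasing size. If
the path meets the current region $L$, replace the segment between its first
and last vertex in $L$ by a path in $G[L]$. Consider an earlier region $J$. If
$J\supseteq L$, both the old and the new segment lie in $J$. Otherwise $J$ is
disjoint from $L$, and the subpath in $J$ is either untouched or removed
entirely.
\end{proof}

Fix these \emph{nice} paths. For a region $W$ and a vertex set $X$, define
\[
 \cov_W(X)=\sum_{L\subseteq W,\ L\cap X\ne\emptyset}\mu_L,\qquad
 M_W=\cov_W(W),\qquad d_W=\max_{u,v\in W}\cov_W(P_{uv}).
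\]
The sum runs over regions, including $W$ itself. Let $P^*_W$ be a nice path
attaining $d_W$. For $u,v\in W$, the path $P_{uv}$ stays in $W$. It enters
exactly those regions that it meets and that do not contain $u$, and it enters
each of them once. Hence
\begin{equation}\label{eq:nice}
 \sum_{L\subseteq W,\ u\in L}\mu_L+\ell(P_{uv})=\cov_W(P_{uv})\le d_W\le M_W .
\end{equation}

\subsection{Ranks and witnesses}
Let $H$ be a digraph on a vertex set $N$ with a feasible circulation $x$, and
let $\mathcal K$ be a laminar family of tight sets. List its members as
$K_1,K_2,\dots$ by nonincreasing size, put $K_0=N$, and define the rank
$\rk(v)=\max\{i:v\in K_i\}$. An arc is \emph{forward}, \emph{backward}, or
\emph{neutral} if the rank increases, decreases, or stays the same along it.
A member contains $v$ exactly when it contains $K_{\rk(v)}$. Thus a neutral
arc neither enters nor leaves any member of $\mathcal K$.

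\begin{lemma}[Witness]\label{lem:witness}
If $B\subseteq N$ meets every member of $\mathcal K$, one can find in
polynomial time a vector $0\le f\le x$ with $f=x$ on forward arcs, $f=0$ on
backward arcs, and $\diver f(v)\ge0$ for all $v\notin B$.
\end{lemma}
\begin{proof}
Choosing $f$ on the neutral arcs is a separate flow problem for each rank $i$.
By the max-flow min-cut theorem, it is solvable if the following holds for
every set $U\subseteq N\setminus B$ of vertices of rank $i$: the forward arcs
entering $U$ have no more $x$-value than the forward and neutral arcs leaving
$U$. For $i=0$, no forward arc enters $U$. For $i\ge1$, the set
$K_i\setminus U$ is nonempty because it meets $B$. Since $K_i$ is tight,
\[
 1\le x(\delta^-(K_i\setminus U))
  =1-x(N\setminus K_i\to U)+x(U\to K_i\setminus U).
\]
All vertices of $K_i$ have rank at least $i$. So every forward arc into $U$
starts outside $K_i$, and no arc from $U$ to $K_i\setminus U$ is backward. The
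condition follows.
\end{proof}

\section{Cores and detours}\label{sec:cores}

\subsection{Decomposing a digraph into cores}
Given vertex weights, the weight of a path is the total weight of its
vertices.

\begin{lemma}[Core decomposition]\label{lem:cores}
For any digraph $H$ with vertex weights $w\ge0$, one can compute in polynomial
time a laminar family $\mathcal S$ and, for each $S\in\mathcal S$, a path
$C_S$ in $H[S]$, its \emph{core}, such that:
\begin{enumerate}[label=(\roman*)]
\item the cores partition the vertex set, and $C_S$ avoids every member
properly contained in $S$;
\item for all $u,v\in S$, some $u$--$v$ path in $H[S]$ has weight at most
$w(C_S)$;
\item a closed walk with vertices both inside and outside $S$ meets $C_{S'}$
for some member $S'\supsetneq S$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put every strongly connected component $S$ of $H$ into $\mathcal S$. For all
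$u,v\in S$ compute a lightest $u$--$v$ path in $H[S]$, and let $C_S$ be a
heaviest of these paths. Then recurse on $H[S\setminus C_S]$. Properties (i)
and (ii) hold by construction.

For (iii), note that the closed walk lies in one strongly connected component
of $H$. Let $S'$ be the smallest member containing it. By laminarity,
$S'\supsetneq S$. If the walk avoided $C_{S'}$, it would lie in a strongly
connected component of $H[S'\setminus C_{S'}]$, which is a smaller member.
\end{proof}

\subsection{Forcing all detours in one rounding}

\begin{lemma}[Detours]\label{lem:detours}
Let $H$ be a digraph with arc costs $c\ge0$ and a circulation $z\ge0$. Let
$\mathcal S$ be a laminar family with $z(\delta^-(S))\ge1$ for all
$S\in\mathcal S$. For each $S$, let $C_S$ be a path in $H[S]$ avoiding every
member properly contained in $S$. Let $\lambda_S$ be an upper bound on
$c(C_S)$ and on all distances in $H$ between vertices of $S$. Then one can
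compute in polynomial time closed walks of total cost at most
\[
 c(z)+3\sum_{S\in\mathcal S}\lambda_S
\]
such that, for each $S\in\mathcal S$, one of them contains both $C_S$ and a
vertex outside $S$.
\end{lemma}
\begin{proof}
We transform $(H,z)$ into a network with a circulation. Each node represents a
vertex of $H$. Each arc represents a walk in $H$ between the corresponding
vertices and has the cost of that walk. Initially all vertices and arcs
represent themselves. Call an arc \emph{incoming} for $S$ if its head is an
original vertex in $S$ and its tail represents a vertex outside $S$. We
process the sets by nonincreasing size, maintaining that the incoming arcs of
each unprocessed set carry at least one unit of flow.

To process $S$, let $C_S$ run from $p$ to $q$. Add new nodes $p_S,q_S$
representing $p,q$, and a \emph{gate} arc $p_Sq_S$ that represents $C_S$ and
carries one unit. Select incoming arcs for $S$ with total flow exactly one,
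splitting at most one arc into two parallel copies. Replace each selected arc
$au$ by two arcs with the same flow:
\begin{itemize}
\item $ap_S$, representing the walk of $au$ followed by a shortest $u$--$p$
path;
\item $q_Su$, representing a shortest $q$--$u$ path.
\end{itemize}
The flow remains a circulation, and its cost grows by at most $3\lambda_S$. If
$au$ was incoming for another unprocessed set $S'$, then $S'\subsetneq S$.
Hence $q\notin S'$, and $q_Su$ is incoming for $S'$. This maintains the
invariant.

Only arcs with an original head are ever replaced. Their number grows by at
most one per step, so the final network has polynomial size. It contains all
gates, and the tail of every arc into $p_S$ represents a vertex outside $S$.

Give each gate the lower bound one and compute an integral minimum-cost
circulation. Our fractional circulation satisfies these bounds, so the
integral one costs at most $c(z)+3\sum_S\lambda_S$. Decompose it into cycles
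with integer multiplicities, and keep a set of at most $|\mathcal S|$ of these
cycles that covers all gates. They represent closed walks in $H$. A cycle
through the gate of $S$ uses an arc into $p_S$, so its walk contains $C_S$ and
a vertex outside $S$.
\end{proof}

The two lemmas already solve the node-weighted case. We do not need this
later, but it shows the argument in its plainest form. For unit weights, the
previous factor was $3+2\sqrt2+\varepsilon$~\cite{Vyg26}.

\begin{corollary}[Node weights]\label{cor:node}
If $G$ is strongly connected and $c(uv)=w(v)\ge0$ for all arcs, a tour of cost
at most $4\LP$ can be computed in polynomial time.
\end{corollary}
\begin{proof}
Assume $|V|\ge2$, so that $\LP\ge w(V)$. Apply Lemma~\ref{lem:cores} to $G$;
then $V\in\mathcal S$. Apply Lemma~\ref{lem:detours} to an optimal LP solution
and $\mathcal S\setminus\{V\}$, with $\lambda_S=w(C_S)$. Add $C_V$ and a
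shortest path back to its start. By property~(iii), every other core is joined
to the core of a larger member, and hence to $C_V$. The union is a tour of
cost at most $\LP+3w(V)$.
\end{proof}

\subsection{Connecting every vertex to a backbone}

\begin{theorem}[Connection to a backbone]\label{thm:connect}
Let $H$ be a digraph on $N$ with a feasible circulation $x$, arc costs
$c\ge0$, and vertex weights $w\ge0$. Let $\mathcal K$ be a laminar family of
tight sets, each meeting a given nonempty set $B\subseteq N$. Suppose that
$c(uv)\le w(v)$ for every arc $uv$ that neither enters nor leaves a member of
$\mathcal K$. Then one can compute in polynomial time an Eulerian multiset $F$
such that every component of $(N,F)$ meets $B$ and
\[
 c(F)\le2c(x)+3w(N\setminus B).
\]
\end{theorem}
\begin{proof}
Take $f$ from Lemma~\ref{lem:witness}. The \emph{split graph} has two copies
$v^0,v^1$ of each vertex, and the following arcs with flow $z$:
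\begin{itemize}
\item $u^0v^0$, with cost $c(e)$ and flow $2f_e$, for each forward or neutral
arc $e=uv$;
\item $u^1v^1$, with cost $c(e)$ and flow $2(x_e-f_e)$, for each backward or
neutral arc $e=uv$;
\item at each $v$, an arc of cost zero and flow $2|\diver f(v)|$, directed
from $v^1$ to $v^0$ if $\diver f(v)\ge0$, and from $v^0$ to $v^1$ otherwise.
\end{itemize}
Then $z$ is a circulation of cost $2c(x)$. Let $H_0$ be the subgraph of
$H[N\setminus B]$ formed by all its vertices and its neutral arcs. A walk can
pass from layer $0$ to layer $1$ only at a vertex of $B$, and the rank is
monotone within each layer. Consequently:
\begin{enumerate}[label=$(*)$]
\item If a closed walk in the split graph avoids the copies of $B$, it stays
in one layer and projects to a closed walk in $H_0$.
\end{enumerate}

Apply Lemma~\ref{lem:cores} to $(H_0,w)$. Each $S\in\mathcal S$ has
$x(\delta^-(S))\ge1$, so its copy $S^j$ in some layer $j=j(S)$ has
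$z(\delta^-(S^j))\ge1$. The chosen copies form a laminar family. A path in
$H_0$ costs at most its weight and is present in both layers. By (i) and (ii),
Lemma~\ref{lem:detours} therefore applies to the split graph, the chosen
copies of the sets and their cores, and $\lambda_S=w(C_S)$. Let $F$ be the
projection of the resulting closed walks. The cores partition $N\setminus B$,
so $F$ has the claimed cost.

We show, by induction from larger to smaller sets, that $F$ connects all of
$C_S$ to $B$. One of the closed walks contains the copy of $C_S$ in $S^j$ and
a node outside $S^j$. If its projection meets $B$, we are done. Otherwise,
by~$(*)$, it stays in layer $j$, and its projection is a closed walk in $H_0$
with a vertex outside $S$. By~(iii), this walk meets the core of a larger
member, which is connected to $B$ by induction.
\end{proof}

Theorem~\ref{thm:vertebrate} is the special case in which $\mathcal K$
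consists of the nonsingleton dual sets, $c=\ell$, and $w(v)=2y_{\{v\}}$.

\section{Recursive augmentation}\label{sec:recursion}
We now allow the backbone to miss regions. The more mass it meets, the cheaper
it is to complete.

\begin{theorem}[Recursive augmentation]\label{thm:augment}
For every region $W$ of a laminar instance, the following can be computed in
polynomial time.
\begin{enumerate}[label=(\alph*)]
\item Given a nonempty $B\subseteq W$, an Eulerian multiset $F$ of arcs of
$G[W]$ such that every component of $(W,F)$ meets $B$ and
\[
 \ell(F)\le11M_W+2d_W-9\cov_W(B).
\]
\item A tour of $G[W]$ of length at most $11M_W-5d_W$.
\end{enumerate}
\end{theorem}
\begin{proof}
For a fixed region, (a) implies (b). Close $P^*_W$ by a nice path;
by~\eqref{eq:nice}, this closed walk has length at most $2d_W$. Add the
multiset from (a) for $B=P^*_W$, whose length is at most $11M_W-7d_W$. By
induction on $|W|$, it remains to prove (a) assuming (b) for all smaller
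regions.

\medskip\noindent\textbf{The quotient.}
Let $\mathcal M$ consist of the maximal regions inside $W$ that miss $B$, and
let $\mathcal K$ consist of the regions $K\subseteq W$, $K\ne V$, that meet
$B$. The members of $\mathcal M$ are disjoint proper subsets of $W$, and
\begin{equation}\label{eq:mass}
 M_W=\cov_W(B)+\sum_{L\in\mathcal M}M_L .
\end{equation}
Obtain $H$ from $G$ by contracting each $L\in\mathcal M$ and, if $W\ne V$,
contracting $V\setminus W$ to a vertex $o$. The circulation $x$ stays
feasible. Each contracted set lies inside or outside each $K\in\mathcal K$, so
we may regard $\mathcal K$ as a laminar family of tight sets in $H$.

Put $w(L)=d_L$ for $L\in\mathcal M$, and $w=0$ at all other vertices,
including $o$. For an arc $e$ of $H$ with head $v$, define
\[
 \hat c(e)=
 \begin{cases}
  d_W&\text{if }v=o,\\
  w(v)+\sum_{K\in\mathcal K:\,e\in\delta^-(K)}\mu_K&\text{otherwise.}
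 \end{cases}
\]
Every arc into $o$ leaves $W\in\mathcal K$, so the cost hypothesis of
Theorem~\ref{thm:connect} holds. Tightness gives
$\hat c(x)\le d_W+\cov_W(B)+\sum_{L\in\mathcal M}d_L$. The theorem thus
returns an Eulerian multiset $\widehat F$ that connects every vertex of $H$ to
$B$ and satisfies
\begin{equation}\label{eq:quotient}
 \hat c(\widehat F)\le2d_W+2\cov_W(B)+5\sum_{L\in\mathcal M}d_L .
\end{equation}

\medskip\noindent\textbf{Lifting.}
Take an Euler tour of each component of $\widehat F$ and read its arcs as arcs
of $G$. At each visit to some $L\in\mathcal M$, insert the nice path from the
head of the entering arc to the tail of the leaving arc. At each visit to $o$,
replace the two arcs at $o$ by the nice path from the tail of the first to the
head of the second. This turns each Euler tour into a single closed walk in
$G[W]$.

Charge to each arc $e$ of $\widehat F$ its own length, if it is kept, and the
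length of the path inserted at its head. We check that this charge is at most
$\hat c(e)$. If $e$ enters $o$, the charge is at most $d_W$. If $e$ leaves
$o$, only the inserted path is charged, and its length is at most the weight
of the head. Any other arc lies in $G[W]$. Each region it enters either
belongs to $\mathcal K$ or lies inside a member $L\in\mathcal M$ containing
its head. The masses of the first kind appear in $\hat c(e)$. Those of the
second kind, together with the inserted path, total at most $d_L=w(L)$
by~\eqref{eq:nice}.

\medskip\noindent\textbf{Completing the contracted regions.}
Let $F$ consist of the lifted walks and, for each $L\in\mathcal M$, the tour
of $G[L]$ from (b). Each lifted walk meets $B$. Together the lifted walks
visit every uncontracted vertex of $W\setminus B$ and at least one vertex of
every $L\in\mathcal M$. Hence every component of $(W,F)$ meets $B$.
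By~\eqref{eq:quotient} and~\eqref{eq:mass},
\[
 \ell(F)\le2d_W+2\cov_W(B)+\sum_{L\in\mathcal M}\bigl(5d_L+11M_L-5d_L\bigr)
 =11M_W+2d_W-9\cov_W(B).
\]
The recursion processes each of the $O(|V|)$ regions at most once, and each
call does polynomial work of its own.
\end{proof}

\section{Tour and path guarantees}\label{sec:guarantees}
We prove Theorem~\ref{thm:main}. In both cases we apply
Proposition~\ref{prop:dual} and let $G$ be the support graph of $x$.

\subsection{Tours}
Adding $V$ to $\mathcal L$ with mass zero gives a laminar instance. The
potentials in~\eqref{eq:dual} cancel on circulations, so $\LP=\ell(x)=M_V$,
and the cost of a tour equals its length. Theorem~\ref{thm:augment}(b) with
$W=V$ gives a tour of cost at most $11\LP$.

\subsection{Paths}
\noindent\textbf{Removing separating sets.}
Suppose that some $L\in\mathcal L$ meets every $s$--$t$ path in $G$. Let $R$
be the set of vertices reachable from $s$ in $G-L$. Then $t\notin R$ and
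$\delta^+(R)\subseteq\delta^-(L)$, so
\[
 1+x(\delta^-(R))=x(\delta^+(R))\le x(\delta^-(L))=1 .
\]
As $x$ is positive on all arcs, $\delta^-(R)=\emptyset$ and
$\delta^+(R)=\delta^-(L)$. We can therefore delete $L$ from $\mathcal L$ and
lower $\pi$ on $R$ by $\mu_L$, and \eqref{eq:dual} still holds. Repeat until
no member separates $s$ from $t$. Now put $M=\sum_{L\in\mathcal L}\mu_L$ and
$\Delta=\pi_s-\pi_t$. By~\eqref{eq:dual},
\begin{equation}\label{eq:shift}
 \LP_{s,t}=M-\Delta,\qquad
 c(Q)=\ell(Q)-\Delta\quad\text{for every $s$--$t$ walk $Q$.}
\end{equation}

\medskip\noindent\textbf{Completing a walk.}
Let $W_1,\dots,W_k$ be the strongly connected components of $G$ in topological
order. No arc leaves $W_k$, so $t\in W_k$. For $i<k$, no arc enters
$U_i=W_1\cup\dots\cup W_i$, so its outflow is one if $s\in U_i$ and zero
otherwise. On the other hand, $\delta^+(W_i)\subseteq\delta^+(U_i)$ has value
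at least one. Hence $s\in W_1$, and $\delta^+(U_i)=\delta^+(W_i)$ has value
exactly one. It follows that no arc skips a component, and that every
$s$--$t$ path meets each $W_i$ in a nonempty subpath.

Add a new vertex $r$ and arcs $tr,rs$ with $x$-value one. This makes $x$ a
feasible circulation in which each $W_i$ is tight. Each $L\in\mathcal L$ is
strongly connected and so lies in one $W_i$. Adding the sets $W_i$ and
$V\cup\{r\}$ with mass zero therefore gives a laminar instance, with the same
lengths on $G$. Put $D=\sum_id_{W_i}$. Since $\sum_iM_{W_i}=M$, we have
$D\le M$.

Given an $s$--$t$ walk $Q$ in $G$, apply Theorem~\ref{thm:augment}(a) to each
$W_i$ with $B=Q\cap W_i$. The added multisets are Eulerian, avoid $r$, and
connect all of $V$ to $Q$. Together with $Q$, they form a spanning $s$--$t$
walk in $G$ of length at most
\begin{equation}\label{eq:complete}
 \ell(Q)+11M+2D-9\sum_i\cov_{W_i}(Q).
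\end{equation}

\medskip\noindent\textbf{Two cheap paths.}
In $G$, contract the maximal members of $\mathcal L$, not counting the sets
just added. Give the contracted vertices capacity one, and leave all other
vertices and all arcs uncapacitated. No contracted vertex separates $s$ from
$t$, so there is an integral $s$--$t$ flow of value two. It contains two
$s$--$t$ paths with no contracted vertex in common. Expanding the contracted
vertices by nice paths gives $s$--$t$ paths $P_1,P_2$ in $G$ that together
enter each $L\in\mathcal L$ at most once. Thus
\begin{equation}\label{eq:two}
 T:=\ell(P_1)+\ell(P_2)=\sum_i\cov_{W_i}(P_1\cup P_2),\qquad
 T-2\Delta=c(P_1)+c(P_2)\ge0 .
\end{equation}

\medskip\noindent\textbf{Two initial walks.}
The walk $Q_1$ uses the arcs of $P_1$ between components. Inside $W_i$, it
takes a nice path to the start of $P^*_{W_i}$, follows $P^*_{W_i}$, and takes
a nice path to the last vertex of $P_1$ in $W_i$. By~\eqref{eq:nice}, each of
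the three pieces has length at most $d_{W_i}$, even when the arc entering
$W_i$ is counted with the first piece. Hence $\ell(Q_1)\le3D$ and
$\sum_i\cov_{W_i}(Q_1)\ge D$. By~\eqref{eq:complete}, the completion of $Q_1$
has length at most $11M-4D$.

The walk $Q_2$ starts along $P_1$. Each time it enters a component, beginning
with $W_1$, it follows its current path through that component. It then takes
a nice path to the first vertex of the other path in that component, and
follows the other path into the next component, or to $t$ if the component is
$W_k$. This walk visits all vertices of $P_1\cup P_2$. It uses each arc of
$P_1$ and each arc of $P_2$ at most once, plus one nice path per component.
Hence $\ell(Q_2)\le T+D$ and $\sum_i\cov_{W_i}(Q_2)\ge T$. The completion of
$Q_2$ has length at most $11M+3D-8T$.

\medskip\noindent\textbf{Combining the bounds.}
Return the shorter completion. Since $D\le M$, and $T\ge2\Delta$
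by~\eqref{eq:two}, its length is at most
\[
 \tfrac13(11M-4D)+\tfrac23(11M+3D-8T)
 =11M+\tfrac23D-\tfrac{16}3T
 \le\tfrac{35}3M-\tfrac{32}3\Delta .
\]
By~\eqref{eq:shift}, its cost is at most
$\frac{35}3(M-\Delta)=\frac{35}3\LP_{s,t}$. All steps take polynomial time.
This proves Theorem~\ref{thm:main}.\qed

\end{document}
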